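# Asymptotic completeness for the translation invariant massive Nelson model with arbitrarily many bosons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gérard, Møller and Rasmussen proved asymptotic completeness for translation invariant Nelson models truncated to at most one boson. Dybalski and Møller removed the truncation below the two-boson threshold. We remove both restrictions in dimension $\nu\ge3$ when the ratio of the coupling constant to the particle mass is small. For a semi-relativistic particle, the wave operators are unitary on the whole Hilbert space. For a non-relativistic particle of mass $M$, they are unitary below the energy $M/2$. The smallness condition does not depend on the energy, the total momentum or the number of bosons.

## 1. Introduction and results

Let $\nu\ge3$, $\mu>0$ and $\omega(k)=\sqrt{k^2+\mu^2}$. Let $\rho\in C_c^\infty(\mathbb R^\nu)$ be a real, radial form factor in momentum space. On the bosonic Fock space $\mathcal F$, with vacuum $|0\rangle$, put
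$$N=d\Gamma(1),\qquad H_f=d\Gamma(\omega),\qquad P_f=d\Gamma(k),\qquad \phi=a(\rho)+a^*(\rho).$$
The Nelson Hamiltonian on $L^2(\mathbb R^\nu)\otimes\mathcal F$ is the direct integral, over the total momentum $P$, of
$$H_g(P)=\Omega(P-P_f)+H_f+g\phi .$$
We treat both standard particle dispersions, each with an energy bound $\Sigma$:

- **(SR)** $\Omega(p)=\sqrt{p^2+M^2}$ and $\Sigma=+\infty$;
- **(NR)** $\Omega(p)=p^2/2M$ and $\Sigma=M/2$.

### Previous results

Gérard, Møller and Rasmussen [1] proved asymptotic completeness for the compression of the Hamiltonian to $N\le1$. For the untruncated massive model, the best result I know of is due to Dybalski and Møller [2]. Using the Mourre estimate of [3], they prove completeness at any coupling below the two-boson threshold, so that there is at most one asymptotic boson. They leave the region above that threshold open.

Many asymptotic bosons are allowed for confined particles [4], and in the theorem of Fröhlich, Griesemer and Schlein on Compton scattering [5]. The latter treats massless bosons with an infrared cutoff, at small coupling and for particle speeds below $1/3$. It uses the fact that every interacting boson outruns the particle, which fails for massive bosons.

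### New results

**Theorem 1.** Fix $\nu,\mu,\rho$ and arbitrary $g_1,M_1>0$. There is $\epsilon_0>0$ such that the following holds whenever
$$|g|\le g_1,\qquad M\ge M_1,\qquad \epsilon:=|g|/M\le\epsilon_0 .$$

There are a smooth convex function $E=\Omega+O(g^2)$ and a smooth family of unit vectors $\psi_p$ such that $H_g(p)\psi_p=E(p)\psi_p$ whenever $E(p)<\Sigma$. For $P\in\mathbb R^\nu$, set
$$H_{\rm as}(P)=E(P-P_f)+H_f,$$
$$J\,a^*(k_1)\cdots a^*(k_n)|0\rangle=a^*(k_1)\cdots a^*(k_n)\,\psi_{P-k_1-\dots-k_n}.$$
Then, for every $P$, the limits
$$\mathcal W^\pm u=\lim_{t\to\pm\infty}e^{itH_g(P)}Je^{-itH_{\rm as}(P)}u$$
exist for all finite-particle vectors $u\in\operatorname{Ran}\mathbf 1(H_{\rm as}(P)<\Sigma)$. They extend to **unitary** maps
$$\mathcal W^\pm:\operatorname{Ran}\mathbf 1(H_{\rm as}(P)<\Sigma)\longrightarrow\operatorname{Ran}\mathbf 1(H_g(P)<\Sigma)$$
that intertwine $H_{\rm as}(P)$ and $H_g(P)$.

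The hypothesis holds for any mass at weak coupling, and for any coupling at large mass. In case (SR), integration over $P$ gives asymptotic completeness on all of $L^2(\mathbb R^\nu)\otimes\mathcal F$. In case (NR), the energy window at $P=0$ contains about $M/2\mu$ boson thresholds.

On each sector with $n\ge1$ bosons, $H_{\rm as}(P)$ is multiplication by a smooth strictly convex function. Hence, below $\Sigma$, every $H_g(P)$ has no singular continuous spectrum and no eigenvalue other than $E(P)$.

The proof also covers every number cutoff. Write $\Pi_n=\mathbf 1(N\le n)$.

**Theorem 2.** For each $M>0$ there is $g_0>0$ such that, for $|g|\le g_0$ and every integer $\mathsf n\ge0$, the conclusion of Theorem 1 holds for $\Pi_{\mathsf n}H_g(P)\Pi_{\mathsf n}$ on $\Pi_{\mathsf n}\mathcal F$. Here, on the $n$-boson sector, $H_{\rm as}$ and $J$ are defined using the dressed energy $E^{(\mathsf n-n)}$ and dressed state $\psi^{(\mathsf n-n)}$ of the model with cutoff $\mathsf n-n$.

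Since $E^{(0)}=\Omega$ and $\psi^{(0)}=|0\rangle$, the case $\mathsf n=1$ concerns exactly the wave operator of [1].

In other respects our hypotheses are narrower than those of [1,2]. We do not treat $\nu\le2$, constant $\omega$, form factors without compact support, or large $|g|/M$. Nor do we treat case (NR) above $M/2$, where Cherenkov radiation becomes possible [6].

### Method and credit

We conjugate the Hamiltonian by a non-unitary dressing transformation that only creates bosons. In case (SR), every term of the new interaction contains exactly one annihilation operator, so its Born series is indexed by trees. A stationary phase estimate, whose constant grows only exponentially with the number of variables, makes this series converge up to the real axis. In case (NR) there is one further term, which acts only at energies above $\Sigma$.

Dressing transformations go back to Friedrichs [7]. The pull-through formula and the construction of scattering states by Cook's method are standard; see [8,9]. Convergent diagram expansions were used in the scattering theory of Fermi gases by Malyshev and collaborators [10]. A stationary phase estimate in fixed dimension related to Lemma 1 appears in [11].

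### Conventions

Choose a ball $B=\{|k|<\Lambda\}$ containing $\operatorname{supp}\rho$. Bosons with momenta outside $B$ are free. Fixing their momenta merely shifts $P$ and adds the same nonnegative constant to $H_g$ and $H_{\rm as}$. By taking direct integrals, it therefore suffices to prove the theorems with $\mathcal F=\Gamma(L^2(B))$. We assume this from now on.

For a function $u$ on $B^n$, not necessarily symmetric, put
$$|u\rangle=\int u(k_1,\dots,k_n)\,a^*(k_1)\cdots a^*(k_n)|0\rangle\,dk,\qquad\text{so that}\quad \||u\rangle\|\le\sqrt{n!}\,\|u\|_2 .$$
For a function of several variables $x_i\in\mathbb R^\nu$, put
$$|f|_j=\sum_{|\alpha_1|,|\alpha_2|,\ldots\le j}\frac{\|\partial_{x_1}^{\alpha_1}\partial_{x_2}^{\alpha_2}\cdots f\|_\infty}{\alpha_1!\,\alpha_2!\cdots}.$$
This norm is submultiplicative. For $m$ variables it is equivalent, up to a factor $C_j^m$, to the maximum of the sup norms that occur in it.

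Fix an even integer $r>\nu$. In Sections 2–5, constants depend only on $\nu,\mu,\rho,g_1,M_1$, on orders of differentiation, and on indicated parameters. We always take $\epsilon$ sufficiently small.

## 2. An oscillatory integral estimate

**Lemma 1.** Let $I_1,\dots,I_n$ be nonempty sets of consecutive integers in $\{1,\dots,L\}$. For $1\le l\le L$, let $\Delta_l\ge0$ and $\pi_l\in\mathbb R^\nu$, and let $E_l$ be a smooth convex function whose derivatives of orders $2,\dots,r$ are bounded by $C_E$. Put
$$\tau_j=\sum_{l\in I_j}\Delta_l,\qquad p_l(k)=\pi_l-\sum_{j:\,l\in I_j}k_j,$$
$$\Phi(k)=\sum_j\tau_j\omega(k_j)+\sum_l\Delta_lE_l(p_l(k)).$$
Let $A(k_1,\dots,k_n,p_1,\dots,p_L)$ be smooth and vanish unless all $k_j\in B$. Then
$$\Big|\int A(k,p(k))e^{-i\Phi(k)}dk\Big|\le C^{n+L}|A|_r\prod_{j=1}^n(1+\tau_j)^{-\nu/2},$$
where $C$ depends only on $\nu,\mu,\Lambda,r,C_E$.

*Proof.* Variables with $\tau_j<1$ can be frozen and then integrated trivially. So assume that all $\tau_j\ge1$.

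Let $a$ run over the $n+L$ indices $j$ and $l$, and put
$$x_j(k)=k_j,\quad f_j=\tau_j\omega,\quad\lambda_j=\tau_j;\qquad x_l(k)=p_l(k),\quad f_l=\Delta_lE_l,\quad \lambda_l=1+\Delta_l .$$
Let $\ell_a$ be the linear part of $x_a$, and let $Q=\sum_a\lambda_a\ell_a^T\ell_a$. The integral equals
$$\pi^{-\nu n/2}(\det Q)^{1/2}\int d\kappa\int du\;e^{-u\cdot Qu}\,(Ae^{-i\Phi})(\kappa+u).\tag{1}$$

For fixed $\kappa$, write $x_a=x_a(\kappa)$ and define
$$\theta_a(w_a)=f_a(x_a+\lambda_a^{-1/2}w_a)-f_a(x_a)-\lambda_a^{-1/2}\nabla f_a(x_a)\cdot w_a,$$
$$b_\kappa(w)=A\big((x_a+\lambda_a^{-1/2}w_a)_a\big)\prod_ae^{-|w_a|^2/2-i\theta_a(w_a)} .$$
The integrand in (1) is then
$$e^{-i\Phi(\kappa)-i\nabla\Phi(\kappa)\cdot u-u\cdot Qu/2}\;b_\kappa\big((\lambda_a^{1/2}\ell_au)_a\big).$$

The derivatives of $\theta_a$ of orders $1,\dots,r$ are bounded by $C\langle w_a\rangle$. On the support of $b_\kappa$ we have $|w_j|\ge|\kappa_j|-\Lambda$. Integrating by parts with $\prod_a(1-\Delta_{w_a})^{r/2}$ gives
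$$|\hat b_\kappa(\zeta)|\le C^{n+L}|A|_r\,\beta(\kappa)\prod_a\langle\zeta_a\rangle^{-r},\qquad \beta(\kappa)=\prod_je^{-(|\kappa_j|-\Lambda)_+^2/4}.$$
Insert the Fourier representation of $b_\kappa$ in (1) and perform the Gaussian integral in $u$. This cancels $(\det Q)^{1/2}$. Since $r>\nu$, we obtain the bound
$$C^{n+L}|A|_r\sup_{\xi}\int\beta(\kappa)\exp\Big(-\tfrac12\big|Q^{-1/2}(\nabla\Phi(\kappa)-\xi)\big|^2\Big)d\kappa .\tag{2}$$

By convexity of the $E_l$,
$$\nabla^2\Phi(\kappa)\ge\bigoplus_j\tau_j\nabla^2\omega(\kappa_j)>0,$$
so $\nabla\Phi$ is injective. As $\det\nabla^2\omega=\mu^2\omega^{-\nu-2}$, we also have $\beta\le C^n\big(\prod_j\tau_j^{-\nu}\big)\det\nabla^2\Phi$. Changing variables to $\nabla\Phi(\kappa)$ bounds (2) by
$$C^{n+L}|A|_r\,(\det Q)^{1/2}\prod_j\tau_j^{-\nu}.\tag{3}$$

It remains to estimate $\det Q$. Let $\mathsf I_{lj}=\mathbf 1(l\in I_j)$. Then
$$\det Q=\det(D+\mathsf I^T\mathsf I)^\nu,\qquad D=\operatorname{diag}(\tau_j)+\mathsf I^T\operatorname{diag}(\Delta_l)\,\mathsf I\ge1 .$$
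The diagonal entries of $D$ are $2\tau_j$. By Hadamard's inequality,
$$\det(D+\mathsf I^T\mathsf I)=\det D\cdot\det(1+\mathsf ID^{-1}\mathsf I^T)\le\det(1+\mathsf I\mathsf I^T)\prod_j2\tau_j .$$
Let $\partial$ be the $L\times L$ difference matrix, $(\partial f)_l=f_l-f_{l-1}$ with $f_0=0$. It has determinant one. Since each $I_j$ is an interval, each column of $\partial\mathsf I$ has at most two nonzero entries, equal to $\pm1$. Using $\det\le e^{\operatorname{tr}}$ for positive matrices,
$$\det(1+\mathsf I\mathsf I^T)=\det\big(\partial\partial^T+(\partial\mathsf I)(\partial\mathsf I)^T\big)\le e^{2L+2n}.$$
Thus $\det Q\le C^{n+L}\prod_j\tau_j^\nu$, and (3) gives the claim. ∎

## 3. The dressed particle

Fix $1<c_1<c_2<\sqrt{\Lambda^2+\mu^2}/\Lambda$, and put $\delta=\inf_{k\in B}(\omega(k)-c_2|k|)>0$.

In case (SR), let $\mathcal P=\mathbb R^\nu$ and $\gamma(p)=g$. In case (NR), let $\mathcal P=\{|p|<c_2M\}$ and $\gamma(p)=g\chi(p/M)$. Here $\chi$ is a fixed smooth radial function with values in $[0,1]$, equal to $1$ on $\{|x|\le c_1\}$ and compactly supported in $\{|x|<c_2\}$.

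For $p\in\mathcal P$, define
$$\omega_p(k)=\omega(k)-\nabla\Omega(p)\cdot k,\qquad e(p)=-\gamma(p)^2\int\frac{\rho^2}{\omega_p},\qquad h_p=d\Gamma(\omega_p)+\gamma(p)\phi-e(p).$$
On $B$ we have $\omega_p\ge\delta$. A Weyl transformation takes $h_p$ to $d\Gamma(\omega_p)$. So $h_p$ has the simple eigenvalue $0$, and the rest of its spectrum lies in $[\delta,\infty)$. Its ground state $\varphi_p$ is the coherent state with amplitude $-\gamma(p)\rho/\omega_p$. Moreover, $N+1\le C(h_p+1)$.

For $p'\in\mathbb R^\nu$, put
$$X(p,p')=\Omega(p'-P_f)-\Omega(p)-\nabla\Omega(p)\cdot(p'-P_f-p),$$
$$K(p,p')=h_p+X(p,p')=H_{\gamma(p)}(p')-\Omega(p)-e(p)-\nabla\Omega(p)\cdot(p'-p).$$
Convexity of $\Omega$ gives $X\ge0$, so $K\ge h_p\ge0$.

**Lemma 2.** Let $p\in\mathcal P$.

(a) For $s>0$,
$$\|\partial_p^\alpha\partial_{p'}^\beta e^{-sK(p,p')}\|\le C\langle p-p'\rangle^{|\alpha|}(1+s)^{|\alpha|+|\beta|}.$$

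(b) $K(p,p)$ has a simple eigenvalue $\eta(p)\in[0,Cg^2/M]$, and the rest of its spectrum lies in $[\delta,\infty)$. Its unit eigenvector $\psi_p$ can be chosen so that $Z(p):=\langle0|\psi_p\rangle\ge c>0$. All derivatives of $\eta$ and $\psi_p$ are bounded.

*Proof.* For $|\alpha|+|\beta|\ge1$ we have, on the common form domain,
$$\pm\,\partial_p^\alpha\partial_{p'}^\beta K\le C\langle p-p'\rangle^{|\alpha|}(K+1).\tag{4}$$
Indeed, the derivatives of $h_p$ are bounded by $C(N+1)$. In case (NR), $X=|p'-p-P_f|^2/2M$, and its derivatives are bounded by $C(X+1)$. In case (SR), the derivatives of $X$ are bounded by $C$ if $\beta\ne0$, and by $C(1+|p-p'|+N)$ if $\beta=0$.

Write $e^{-sK}$ as a Cauchy integral over the rays $\zeta=-1/s+te^{\pm i\pi/4}$, $t\ge0$. On these rays,
$$\|(K-\zeta)^{-1}\|\le C/|\zeta|,\qquad \|(K+1)(K-\zeta)^{-1}\|\le C(1+s).$$
By (4), the $(\alpha,\beta)$ derivative of the resolvent is bounded by $|\zeta|^{-1}$ times the right side of (a). The integral $\int|e^{-s\zeta}|\,|d\zeta|/|\zeta|$ is finite and independent of $s$. This proves (a).

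Since $\|\nabla^2\Omega\|\le1/M$, we have $X(p,p)\le P_f^2/2M$. Hence
$$\langle\varphi_p,K(p,p)\varphi_p\rangle\le Cg^2/M\le\delta/4 .$$
Together with $K\ge h_p$, the min–max principle gives the spectral statement in (b). Also,
$$\delta\,\|\psi_p-\langle\varphi_p,\psi_p\rangle\varphi_p\|^2\le\langle\psi_p,h_p\psi_p\rangle\le C\epsilon .$$
As $\langle0|\varphi_p\rangle$ is bounded below, so is $Z$. The derivative bounds follow from (4) and Riesz integrals over $|\zeta|=\delta/2$. ∎

Put $E=\Omega+e+\eta$ and $\Psi_p=\psi_p/Z(p)$. In case (NR), $\gamma$ vanishes near $\partial\mathcal P$, and we extend smoothly by $E=\Omega$ and $\psi_p=|0\rangle$ outside $\mathcal P$. Then, for all $p$,
$$H_{\gamma(p)}(p)\Psi_p=E(p)\Psi_p,\qquad |E(p)-\Omega(p)|\le Cg^2 ,$$
and all derivatives of $E$ of order at least two are bounded. Since $g^2\le g_1\epsilon M$, in case (NR) we have
$$E(p)-\Sigma\ge c\,\Omega(p)\ge cM/2\qquad\text{for }|p|\ge c_1M.\tag{5}$$
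In particular, $E(p)<\Sigma$ implies $\gamma(p)=g$.

We next describe $\Psi_p$ using the successive particle momenta as variables.

**Lemma 3.** There are smooth functions $F_m(p_0,\dots,p_m)$, with $F_0=1$, such that
$$\Psi_p=\sum_{m\ge0}\big|F_m(p,\,p-q_1,\dots,\,p-q_1-\dots-q_m)\big\rangle,\qquad |F_m|_j\le\frac{(C_j|g|)^m}{m!}\tag{6}$$
for every $j$. Here $q_1,\dots,q_m$ are the boson variables.

*Proof.* We may assume $p_0=p\in\mathcal P$. Write $\gamma=\gamma(p_0)$, $\Psi=\Psi_{p_0}$ and $q_i=p_{i-1}-p_i$.

For large $n$, the eigenvalue equation shows that the $n$-boson components of $\Psi$ satisfy
$$\|\Psi_n\|\le C_{p}\,n^{-1/2}(\|\Psi_{n-1}\|+\|\Psi_{n+1}\|).$$
By iteration, $\Psi$ lies in the domain of every power of $N$. Applying annihilation operators to the eigenvalue equation gives, for almost every $q$, the pull-through formula
$$a(q_1)\cdots a(q_m)\Psi=-\gamma R_m\sum_{i=1}^m\rho(q_i)\prod_{l\ne i}a(q_l)\Psi,$$
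where
$$R_l=\big(K(p_0,p_l)-\eta(p_0)+d_l\big)^{-1},\qquad d_l=\sum_{i\le l}\omega_{p_0}(q_i)\ge l\delta .$$
Iterating produces a sum over the $m!$ orderings of the $q_i$. This cancels the factor $1/m!$ in the Fock expansion of $\Psi$, so the expansion in (6) holds with
$$F_m=(-\gamma)^m\prod_{i=1}^m\rho(q_i)\;\langle0|R_m\cdots R_1\Psi\rangle .\tag{7}$$

Put $\sigma_i=s_i+\dots+s_m$. Then
$$R_m\cdots R_1=\int_{\mathbb R_+^m}e^{-s_mK(p_0,p_m)}\cdots e^{-s_1K(p_0,p_1)}\;e^{\sigma_1\eta(p_0)}\prod_ie^{-\sigma_i\omega_{p_0}(q_i)}\,ds .$$
Insert this in (7), grouping $\rho(q_i)$ with $e^{-\sigma_i\omega_{p_0}(q_i)}$. Each $p_i$ with $i\ge1$ then occurs in at most three factors, and $p_0$ occurs in at most $3m+2$ factors.

Differentiate at most $j$ times in each variable. This gives at most $3^{jm}(3m+2)^j$ terms, and each factor is differentiated at most $3j$ times. The weights $\langle p_0-p_i\rangle$ from Lemma 2(a) contribute at most $(1+m\Lambda)^j$ in total. Since $s_i\le\sigma_i$ and $\eta\le\delta/4$, the differentiated integrand is bounded by
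$$(C_j|g|)^m\exp\Big(-\frac\delta2\sum_i\sigma_i\Big).$$
Finally, $\sum_i\sigma_i=\sum_iis_i$, so the exponential has integral $(2/\delta)^m/m!$. ∎

In particular, $\|N^2\psi_p\|\le C|g|$.

**Lemma 4.** $E$ is convex.

*Proof.* $E$ is radial, so it suffices to prove convexity along the first coordinate axis, inside $\mathcal P$. Let primes denote derivatives along that axis, and put $\mathsf H=H_{\gamma(p)}(p)$. The spectral gap of $\mathsf H$ is at least $\delta/2$, so second-order perturbation theory gives
$$E''\ge\langle\psi_p,\mathsf H''\psi_p\rangle-\frac4\delta\,\|(\mathsf H'-\partial_1\Omega(p))\psi_p\|^2 .$$

In case (NR), $\mathsf H''=M^{-1}+\gamma''\phi$ and $\mathsf H'-\partial_1\Omega(p)=-P_{f,1}/M+\gamma'\phi$. Hence $E''\ge M^{-1}(1-C\epsilon)>0$.

In case (SR), write $\Omega=\Omega(p)$. The operator $\mathsf H''=\partial_1^2\Omega(p-P_f)$ is nonnegative and commutes with $N$. Its vacuum component therefore gives
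$$\langle\psi_p,\mathsf H''\psi_p\rangle\ge Z^2M^2\Omega^{-3}.$$
For $p$ on the axis and all $q$,
$$|\partial_1\Omega(p-q)-\partial_1\Omega(p)|\le M^2\Omega^{-3}|q|+C\Omega^{-2}|q|^2 .$$
This is Taylor's formula if $|q|\le\Omega/2$, and it follows from $|\nabla\Omega|\le1$ otherwise. Consequently,
$$E''\ge Z^2M^2\Omega^{-3}-Cg^2(M^4\Omega^{-6}+\Omega^{-4})\ge M^2\Omega^{-3}(Z^2-C\epsilon)>0 .\qquad∎$$

## 4. The dressing transformation

Fix $P$, and abbreviate $H=H_g(P)$ and $H_{\rm as}=H_{\rm as}(P)$.

A *kernel* is a sequence $G=(G_m(p_0,\dots,p_m))_{m\ge0}$. Define
$$(G'G)_m=\sum_{l=0}^mG_l(p_0,\dots,p_l)\,G'_{m-l}(p_l,\dots,p_m),\qquad\|G\|_x=\sum_mx^m|G_m|_r .$$
For each $x>0$, the kernels of finite norm form a unital Banach algebra. Let
$$(\tau_kG)_m=G_m(p_0-k,\dots,p_m-k).$$

Kernels act on the space $\widehat{\mathcal F}=\prod_n\mathcal F_n$ of all sequences of $n$-boson vectors by
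$$\operatorname{Op}(G)|u\rangle=\sum_m\big|\,u(k_1,\dots,k_n)\,G_m(p,p-q_1,\dots,p-q_1-\dots-q_m)\big\rangle,$$
where $p=P-\sum_ik_i$. We have $\operatorname{Op}(G')\operatorname{Op}(G)=\operatorname{Op}(G'G)$. The block $\mathcal F_n\to\mathcal F_{n+m}$ has norm at most
$$\sqrt{(n+m)!/n!}\;|B|^{m/2}\,\|G_m\|_\infty .\tag{8}$$
The operators $H$ and $H_{\rm as}$ also act on $\widehat{\mathcal F}$. For all these operators, and for $V$ and $S$ below, each component of the output depends boundedly on finitely many components of the input.

Put $W=\operatorname{Op}(F)$. Then
$$W a^*(k_1)\cdots a^*(k_n)|0\rangle=a^*(k_1)\cdots a^*(k_n)\Psi_{P-\sum k_i},\qquad J=W\,Z(P-P_f).$$
By (6) and (8), $N^jW\Pi_n$ is bounded for all $j,n$. In particular, $W$ maps finite-particle vectors into the domain of $H$.

We have $(H_g(p)-E(p))\Psi_p=(g-\gamma(p))\phi\Psi_p$. This vector is represented, as in (6), by the kernel
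$$Y_m=(g-\gamma(p_0))\Big[F_{m-1}(p_0,\dots,p_{m-1})\,\rho(p_{m-1}-p_m)+\sum_{l=0}^m\int\rho(k)F_{m+1}(p_0,\dots,p_l,p_l-k,\dots,p_m-k)\,dk\Big],$$
where $F_{-1}=0$. Lemma 3 with $j=2r$ gives $\|Y\|_x\le C_x|g|$.

Repeated use of
$$H_g(P)a^*(k)=a^*(k)\big(H_g(P-k)+\omega(k)\big)+g\rho(k)$$
now yields
$$HW=WH_{\rm as}+g\int\rho(k)\operatorname{Op}(\tau_kF)\,a(k)\,dk+\operatorname{Op}(Y).$$
Since $F_0=1$, the inverse kernel $F^{-1}$ exists degree by degree. Thus, on $\widehat{\mathcal F}$,
$$HW=W(H_{\rm as}+V+S),\tag{9}$$
where
$$V=\int\operatorname{Op}(\mathsf v(k))\,a(k)\,dk,\qquad\mathsf v(k)=g\rho(k)F^{-1}\tau_kF,$$
$$S=\operatorname{Op}(\mathsf s),\qquad\mathsf s=F^{-1}Y .$$
Note that $\mathsf v_0=g\rho(k)$. In case (SR), $S=0$. In case (NR), $\mathsf s_m$ vanishes for $|p_0|\le c_1M$.

In the norm $|\mathsf v_m|_r$, we count $k$ as one of the variables.

**Lemma 5.** Fix $x>0$. For small $\epsilon$, we have $\|F^{-1}\|_x\le C_x$ and $\|\mathsf s\|_x\le C_x|g|$. Moreover, uniformly in $|g|\le g_1$ and $M\ge M_1$,
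$$\sum_{m\ge1}x^m|\mathsf v_m|_r\longrightarrow0\qquad\text{as }\epsilon\to0 .$$

*Proof.* Put $\beta_\sigma(p,q)=-\gamma(p)\rho(q)e^{-\sigma\omega_p(q)}$, extended by zero for $p\notin\mathcal P$. Then
$$|\nabla_p\beta_\sigma|\le C\epsilon\,e^{-\delta\sigma/2}.\tag{10}$$
Let $b_\sigma$ be the kernel whose only nonzero entry is $\beta_\sigma(p_0,p_0-p_1)$, in degree one. It satisfies $\int_0^\infty|b_\sigma|_j\,d\sigma\le C_j$ for every $j$. Consider the ordered exponential
$$F^\circ=\sum_{m\ge0}\int_{\sigma_1>\dots>\sigma_m>0}b_{\sigma_m}\cdots b_{\sigma_1}\,d\sigma .$$
We have $|F^\circ_m|_j\le C_j^m/m!$. Its inverse is the oppositely ordered exponential of $-b_\sigma$, so $\|(F^\circ)^{-1}\|_x\le e^{Cx}$.

In the notation of Lemma 3,
$$(R_l^{-1}-d_l)\Psi=\big[\Omega(p_l-P_f)-\Omega(p_0-P_f)-\nabla\Omega(p_0)\cdot(p_l-p_0)\big]\Psi .$$
This has norm at most $C_l/M$, because $\|\nabla^2\Omega\|\le1/M$ and $|p_l-p_0|\le l\Lambda$. Hence $R_l\Psi=d_l^{-1}\Psi+O_l(1/M)$. Inserting this in (7) gives, in sup norm,
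$$F_m=\int_{\sigma_1>\dots>\sigma_m>0}\prod_i\beta_{\sigma_i}(p_0,q_i)\,d\sigma+O_m(\epsilon).$$
By (10), the functions
$$F_m-F_m^\circ\qquad\text{and}\qquad\rho(k)(\tau_kF-F)_m$$
are therefore both $O_m(\epsilon)$ in sup norm.

By Lemma 3, their $|\cdot|_j$ norms are at most $C_j^m/m!$ for every $j$. Interpolation between the sup norm and higher derivatives shows that their $|\cdot|_r$ norms tend to zero for each fixed $m$. By dominated convergence, so do the sums over $m$ with weights $x^m$.

In particular $\|F-F^\circ\|_x\to0$, and a Neumann series gives the bound on $F^{-1}$. The bound on $\mathsf s$ follows. The last assertion follows from
$$\mathsf v(k)-g\rho(k)=gF^{-1}\rho(k)(\tau_kF-F).\qquad∎$$

## 5. The tree expansion

Let $\xi=a^*(f_1)\cdots a^*(f_{n_0})|0\rangle$ with $n_0\ge0$ and $f_i\in C_c^\infty(B)$. Such vectors span a dense subspace of $\mathcal F$. We can write $\xi=\operatorname{Op}(G)|0\rangle$, where the only nonzero entry of $G$ is $\prod_if_i(p_{i-1}-p_i)$.

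Put $\mathsf u=F^{-1}G$, and let
$$\mathcal D=\{z:\operatorname{Im}z\ge0,\ \operatorname{Re}z<\Sigma\},\qquad R_{\rm as}(z)=(H_{\rm as}-z)^{-1}.$$
For $z$ in the interior of $\mathcal D$, define
$$T^{(j)}(z)=\big[-(V+S)R_{\rm as}(z)\big]^j\operatorname{Op}(\mathsf u)|0\rangle\in\widehat{\mathcal F}.$$

**Proposition 6.** Fix $\Theta\ge1$. If $\epsilon$ is small enough, independently of $P$ and $\xi$, then $T^{(j)}(z)=\sum_n|t_n^{(j)}(z;\cdot)\rangle$. The functions $t^{(j)}_n$ are continuous on $\mathcal D\times B^n$, analytic in $z$ in the interior of $\mathcal D$, and satisfy
$$\sum_{j,n}\Theta^n\sup_{\mathcal D\times B^n}|t_n^{(j)}|<\infty .\tag{11}$$

*Proof.* **Step 1: histories.** Expanding $T^{(j)}$ gives a sum over *histories*, that is, sequences of nodes $0,1,\dots,j$ of the following kinds.

- Node $0$ creates $m_0$ numbered bosons, with kernel $\mathsf u_{m_0}$.
- A $V$-node $i$ absorbs one specified boson among those present and creates $m_i$ numbered bosons, with kernel $\mathsf v_{m_i}$.
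- An $S$-node $i$ creates $m_i$ numbered bosons, with kernel $\mathsf s_{m_i}$.

Bosons that are never absorbed are called outgoing. For given $j$ and $n$, only finitely many histories have $n$ outgoing bosons. We let $t_n^{(j)}$ be the sum of their contributions, as functions of the outgoing momenta.

Write the resolvent immediately preceding a $V$-node as
$$i\int_0^\infty e^{-i\Delta(H_{\rm as}-z)}d\Delta .$$
By (5), the resolvent immediately preceding an $S$-node can be written, on the support of $\mathsf s$, as
$$\int_0^\infty e^{-s(H_{\rm as}-z)}ds .$$
For $\operatorname{Im}z>0$ all integrals converge absolutely, so we may integrate over the absorbed momenta first.

**Step 2: one history.** List, in chronological order, the $m_i+1$ particle-momentum arguments of each node. The list has length $L=\sum_i(m_i+1)$. Each entry equals $P$ minus the momenta of the bosons then present. Each absorbed boson is present on an interval of this list.

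Attach the waiting time $\Delta$ of each $V$-node to the last entry of the preceding node, and attach waiting time zero to all other entries. The lifetime $\tau$ of an absorbed boson is the sum of the waiting times on its interval. For fixed outgoing momenta and fixed $\Delta$'s and $s$'s, the integral over the absorbed momenta has the form treated in Lemma 1, with $E_l=E$.

The factors $e^{iz\Delta}$ and the propagators of outgoing bosons have modulus at most one and do not depend on the absorbed momenta. The amplitude $A$ is the product of the following factors.

- The factor $\mathsf u_{m_0}$.
- For each $V$-node, a factor $\mathsf v_{m_i}(k;\cdot)\,e^{-\sigma\omega(k)}$, where $\sigma\ge0$ is a sum of some of the $s$'s. Since $\omega\ge\mu$, its norm is at most $C|\mathsf v_{m_i}|_r$, uniformly in $\sigma$.
- For each $S$-node, a factor $\mathsf s_{m_i}(p_0,\dots)\,e^{-s(E(p_0)-z)}$. On its support, (5) holds and all derivatives of $E$ are $O(\Omega(p_0))$. Its norm is therefore at most $Ce^{-cMs}|\mathsf s_{m_i}|_r$.

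Apply Lemmas 1 and 4, and integrate over the $s$'s. There are at most $L$ absorbed bosons, so the contribution of the history is bounded by
$$\prod_iC_0^{m_i+1}w_i\;\int d\Delta\prod_{\rm absorbed}(1+\tau)^{-\nu/2}.\tag{12}$$
Here $w_i$ is $|\mathsf u_{m_0}|_r$, $|\mathsf v_{m_i}|_r$ or $M^{-1}|\mathsf s_{m_i}|_r$, according to the type of the node. The constant $C_0$ is independent of $P,\xi,z,\Theta$ and $\epsilon$.

These bounds hold on all of $\mathcal D$. The integral in (12) is finite, as we show next, so dominated convergence gives the stated continuity and analyticity.

**Step 3: summing over time orderings.** Associate a rooted tree with each history. Give node $i$ its $m_i$ numbered boson slots and one extra slot. A boson slot leads to the $V$-node that absorbs that boson, and is empty if the boson is outgoing. The extra slot leads to node $i+1$ if that is an $S$-node, and is empty otherwise.

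For a fixed history, the map from waiting times to lifetimes is linear and triangular with unit diagonal. It therefore preserves Lebesgue measure.

Conversely, the tree and the lifetimes determine a time for each node. The root has time $0$. A $V$-node has its parent's time plus the corresponding lifetime, and an $S$-node has its parent's time. When all waiting times of $V$-nodes are positive, these data determine the history: the $V$-nodes occur in increasing order of time, and each $S$-node directly follows its parent.

Thus different histories with the same tree occupy disjoint regions of the space of lifetimes, up to null sets. For a tree with $v$ nodes of type $V$, the sum of their integrals in (12) is at most $\ell^{\,v}$, where
$$\ell=\int_0^\infty(1+\tau)^{-\nu/2}d\tau<\infty .$$
Here we use $\nu\ge3$.

**Step 4: summing over trees.** Put
$$\mathbf v(x)=\ell\sum_mC_0^{m+1}|\mathsf v_m|_r\,x^m,\qquad\mathbf s(x)=M^{-1}\sum_mC_0^{m+1}|\mathsf s_m|_r\,x^m .$$
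Give an empty boson slot the weight $\Theta$ and an empty extra slot the weight $1$. Let $x_d$ and $y_d$ be the total weights of all ways to fill a boson slot and an extra slot, respectively, to depth at most $d$. Then $x_0=\Theta$, $y_0=1$, and
$$x_{d+1}=\Theta+\mathbf v(x_d)\,y_d,\qquad y_{d+1}=1+\mathbf s(x_d)\,y_d .$$

We have $\mathbf v(0)\le A_0:=\ell C_0g_1|\rho|_r$. Set $x_*=\Theta+2A_0+2$. By Lemma 5 with $x=C_0x_*$, for small $\epsilon$,
$$\mathbf v(x_*)\le A_0+1,\qquad\mathbf s(x_*)\le\tfrac12 .$$
By induction, $x_d\le x_*$ and $y_d\le2$ for all $d$. The sum in (11) is therefore at most $2C_0\|\mathsf u\|_{C_0x_*}$, which is finite by Lemma 5. ∎

Put $G_1=g_1\|\rho\|_2$. We now fix $\Theta\ge1$ so that
$$\theta:=\Theta|B|^{-1/2}\ge2G_1/\mu,$$
and we fix $\epsilon_0$ accordingly. Let $t_n=\sum_jt_n^{(j)}$ and $T(z)=\sum_n|t_n(z;\cdot)\rangle$.

**Proposition 7.** For $z$ in the interior of $\mathcal D$,
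$$(H-z)^{-1}\xi=WR_{\rm as}(z)T(z)\qquad\text{in }\widehat{\mathcal F}.$$

*Proof.* The series for $T$ converges componentwise, so
$$(H_{\rm as}+V+S-z)R_{\rm as}(z)T(z)=\operatorname{Op}(\mathsf u)|0\rangle .$$
By (9), the difference $w$ of the two sides of the asserted identity solves $(H-z)w=0$ in $\widehat{\mathcal F}$. By (6) and (11), the sequence
$$b_n=\theta^n\|w_n\|/\sqrt{n!}$$
is bounded.

Suppose that $\operatorname{Re}z=-\lambda$ with $\lambda\ge2G_1\theta+\mu$. The equation for $w$ gives
$$(\mu n+\lambda)\|w_n\|\le G_1\big(\sqrt n\,\|w_{n-1}\|+\sqrt{n+1}\,\|w_{n+1}\|\big).$$
Hence, with $b_{-1}=0$,
$$(\mu n+\lambda)b_n\le G_1\theta\,b_{n-1}+G_1\theta^{-1}(n+1)\,b_{n+1}\le\tfrac12(\mu n+\lambda)\sup_lb_l .$$
So $w=0$ for these $z$. Each $w_n$ is analytic in the interior of $\mathcal D$, and therefore $w=0$ throughout. ∎

## 6. Proof of Theorem 1

The assertions about $E$ and $\psi_p$ were proved in Section 3. Complex conjugation of momentum wave functions commutes with $H$, $H_{\rm as}$ and $J$, so it suffices to treat $t\to+\infty$. From now on, constants may depend on $P$ and on the vectors considered.

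Let $\mathcal E_n(k)=E(P-\sum_ik_i)+\sum_i\omega(k_i)$, the symbol of $H_{\rm as}$ on $\mathcal F_n$. We write $Z$ for the bounded, boundedly invertible operator $Z(P-P_f)$.

### Existence

Let $u\in C_c^\infty(B^n\cap\{\mathcal E_n<\Sigma\})$ be symmetric. By (5), $Se^{-itH_{\rm as}}|u\rangle=0$. By (9), the vector $(HW-WH_{\rm as})e^{-itH_{\rm as}}|u\rangle$ vanishes if $n=0$. For $n\ge1$, it is the sum over $m\ge0$ of the vectors with coefficient functions
$$ng\int\rho(k)\,u(k,k')\,F_m(p,p-q_1,\dots,p-q_1-\dots-q_m)\,e^{-it\mathcal E_n(k,k')}\,dk,$$
where $k'\in B^{n-1}$ and $p=P-k-\sum_ik_i'$.

Apply Lemma 1 with one integration variable and $L=m+1$. By (6), this function is bounded by $C^{m+1}(1+t)^{-\nu/2}/m!$. Since $\sum_m\sqrt{(n+m)!}\,C^m/m!<\infty$ for every $C$,
$$\|(HW-WH_{\rm as})e^{-itH_{\rm as}}|u\rangle\|\le C(1+t)^{-\nu/2}.$$

Now $J=WZ$, and $Z$ preserves this class of test functions. Cook's argument therefore gives the limit defining $\mathcal W^+|u\rangle$. Since $J\Pi_n$ is bounded, the limit exists for all finite-particle vectors in $\operatorname{Ran}\mathbf 1(H_{\rm as}<\Sigma)$.

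### Isometry

Take two test functions $u,u'$ as above, with $n$ and $n'$ variables. In
$$\big\langle Je^{-itH_{\rm as}}|u'\rangle,\;Je^{-itH_{\rm as}}|u\rangle\big\rangle,$$
normal order the explicit creation and annihilation operators. Because $\|\psi_p\|=1$, the fully contracted terms sum to the scalar product of $|u'\rangle$ and $|u\rangle$.

Every other term is the integral of $e^{it(\mathcal E_{n'}(k')-\mathcal E_n(k))}$ against a compactly supported function, with the contracted variables identified. This function is bounded, since (6) bounds $\|a(q_1)\cdots a(q_l)\psi_p\|$ uniformly in $p$ and $q$.

The phase is strictly convex or strictly concave in any uncontracted variable, so its gradient vanishes only on a null set. The term therefore tends to zero by the Riemann–Lebesgue lemma.

Thus $\mathcal W^+$ extends to an isometry. By construction, $e^{isH}\mathcal W^+=\mathcal W^+e^{isH_{\rm as}}$. Its range is therefore a closed subspace of $\operatorname{Ran}\mathbf 1(H<\Sigma)$.

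### Completeness

Let $\xi$ be as in Section 5. Let $I$ be a bounded open interval with $\sup I<\Sigma$ and $E(P)\notin\partial I$. Define
$$u_n(k)=\mathbf 1_I(\mathcal E_n(k))\;t_n(\mathcal E_n(k);k),\qquad u=\sum_n|u_n\rangle .$$
Since $\mathcal E_n\ge\mu n-C$, this is a finite-particle vector. Put $u^+=\mathcal W^+Z^{-1}u$. We shall prove that
$$\mathbf 1_I(H)\xi=u^+.\tag{13}$$

Write $z=\lambda+iy$. If $\mathcal E_n(k)\notin\partial I$, then boundedness and continuity of $t_n$ give
$$y\int_I\frac{|t_n(z;k)-u_n(k)|^2}{|\mathcal E_n(k)-z|^2}\,d\lambda\longrightarrow0\qquad(y\downarrow0).$$
The excluded $k$ form a null set, and the expression is at most $4\pi\sup|t_n|^2$. We also have $\Pi_nW=\Pi_nW\Pi_n$, and this operator is bounded. Dominated convergence and Proposition 7 therefore give, for every $n$,
$$y\int_I\big\|\Pi_n\big[(H-z)^{-1}\xi-WR_{\rm as}(z)u\big]\big\|^2d\lambda\longrightarrow0 .\tag{14}$$

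By Plancherel's theorem and the existence of $\mathcal W^+$,
$$y\int_{\mathbb R}\|WR_{\rm as}(z)u-(H-z)^{-1}u^+\|^2d\lambda=2\pi y\int_0^\infty e^{-2yt}\|We^{-itH_{\rm as}}u-e^{-itH}u^+\|^2dt\longrightarrow0 .\tag{15}$$
Put $\zeta=\xi-u^+$ and $w(z)=(H-z)^{-1}\zeta$. By (14) and (15),
$$y\int_I\|\Pi_nw(z)\|^2d\lambda\longrightarrow0\qquad\text{for every }n.$$

To remove $\Pi_n$, use the form bound $N\le C(H+C)$. For $\lambda\in I$, it gives
$$\langle w,Nw\rangle\le C_I(\|w\|^2+\|\zeta\|^2).$$
If $n\ge2C_I$, it follows that $\|w\|^2\le2\|\Pi_nw\|^2+\|\zeta\|^2$. By the spectral theorem and Fatou's lemma,
$$\pi\|\mathbf 1_I(H)\zeta\|^2\le\liminf_{y\downarrow0}\;y\int_I\|(H-z)^{-1}\zeta\|^2d\lambda=0 .$$
The intertwining property gives $\mathbf 1_I(H)u^+=u^+$, and (13) follows.

As $\xi$ and $I$ vary, the vectors $\mathbf 1_I(H)\xi$ span a dense subspace of $\operatorname{Ran}\mathbf 1(H<\Sigma)$. Hence $\mathcal W^+$ is onto. ∎

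## 7. Proof of Theorem 2

Fix $M$ and take $g$ small. We give the changes to the preceding proof; all bounds are uniform in $\mathsf n$. Bosons with momenta outside $B$ now also lower the cutoff, so the reduction to $\Gamma(L^2(B))$ still applies.

**Dressed states.** For each integer $b\ge0$, let $K^{(b)}$ be the compression of $K$ to $\Pi_b\mathcal F$. It inherits positivity, the bound (4), and the lower bound $\delta$ on the second min–max value, if there is one. In Lemma 2(b), use the trial vector $|0\rangle$, for which
$$\langle0|K(p,p)|0\rangle=-e(p)\le Cg^2 .$$
The rest of that proof is unchanged and defines $E^{(b)}$, $\psi^{(b)}$ and $\Psi^{(b)}$.

Since $a(q)\Pi_b=\Pi_{b-1}a(q)$, formula (7) holds for $m\le b$ with $R_l$ replaced by
$$\big(K^{(b-l)}(p_0,p_l)-\eta^{(b)}(p_0)+d_l\big)^{-1}\Pi_{b-l}.$$
For $m>b$, set $F_m^{(b)}=0$. The extra projections are constant contractions, so the proofs of Lemmas 3 and 4 apply uniformly in $b$.

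**Kernels.** A kernel now carries an upper index $b$, the number of bosons that may still be created, and it vanishes in degrees $m>b$. On the $n$-boson sector, $\operatorname{Op}$ uses $b=\mathsf n-n$. Define
$$(G'G)^{(b)}_m=\sum_{l\le\min(m,b)}G_l^{(b)}\,G'^{\,(b-l)}_{m-l},$$
$$(\tau_kF)_m^{(b)}=F_m^{(\max(b-1,0))}(p_0-k,\dots,p_m-k),$$
and take the supremum over $b$ in each norm $|G_m|_r$. Let $Y^{(b)}$ be the kernel of $(g-\gamma(p))\Pi_b\phi\Psi_p^{(b)}$.

Because $\Pi_{b}a^*(k)=a^*(k)\Pi_{b-1}$, the computation leading to (9) is unchanged. By (6), both $F-1$ and $\rho(k)(\tau_kF-1)$ are $O(|g|)$ in every norm $\|\cdot\|_x$. Lemma 5 therefore follows directly from a Neumann series.

**Expansion and wave operators.** A history determines the index $b$ at every position. Lemma 1 allows a different convex function $E_l$ at each position. Sections 5 and 6 therefore apply as written, with
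$$\mathcal E_n(k)=E^{(\mathsf n-n)}\Big(P-\sum_ik_i\Big)+\sum_i\omega(k_i),\qquad n\le\mathsf n.\qquad∎$$
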